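\documentclass[11pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,esint,hyperref}

\newtheorem{thma}{Theorem}
\newtheorem{quoted}{Theorem}
\renewcommand{\thequoted}{\Alph{quoted}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cM}{\mathcal M}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\fF}{\mathfrak F}

\begin{document}

\title[The curved triangular Hilbert transform]{The full range of exponents for the curved triangular Hilbert transform and the twisted paraproduct}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{42B15, 42B20, 42B25, 60G42}

\begin{abstract}
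The triangular Hilbert transform along the parabola is shown to map $L^p\times L^q$ to $L^r$ whenever $1<p,q<\infty$ and $1/r=1/p+1/q$, as do its maximal truncations. No other exponents are possible, even for weak type bounds. The exact range of the associated maximal function is also found.

The proof rests on an $L^1\times L^1\to L^{1/2}$ inequality at a single scale and on bounds for the twisted paraproduct in the range $r\ge2$, which had been open.
\end{abstract}

\maketitle

\section{Introduction}

For functions $f,g$ on $\R^2$ form the bilinear average
\begin{equation}\label{eq:A}
A(f,g)(x,y)=\int_{1/2\le|t|\le2}f(x+t,y)\,g(x,y+t^2)\,dt .
\end{equation}
Christ, Durcik and Roos \cite{CDR} discovered that smooth versions of this average, viewed as maps $L^2\times L^2\to L^1$, gain a power of the frequency. From this they obtained bounds for the singular integral and the maximal function built from the parabolic dilates of $A$. Their bounds cover part of the range of exponents allowed by scaling, and they asked about the rest \cite[\S6, Problem 3]{CDR}. This paper determines the range exactly.

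Unless otherwise stated, $r$ is defined by
\begin{equation}\label{eq:holder}
\frac1r=\frac1p+\frac1q .
\end{equation}

\subsection{The singular integral}
The curved triangular Hilbert transform and its maximal truncation are
\begin{align*}
T(f,g)(x,y)&=\mathrm{p.v.}\int_\R f(x+t,y)\,g(x,y+t^2)\,\frac{dt}t,\\
T_*(f,g)(x,y)&=\sup_{0<a<b<\infty}\Big|\int_{a<|t|<b}f(x+t,y)\,g(x,y+t^2)\,\frac{dt}t\Big| .
\end{align*}

\begin{thma}\label{thm:main}
For all $p,q\in(1,\infty)$,
\[ \|T_*(f,g)\|_r\le C_{p,q}\|f\|_p\|g\|_q .\]
In particular, for $f\in L^p$ and $g\in L^q$ the principal value $T(f,g)$ exists almost everywhere, and $T$ is bounded from $L^p\times L^q$ to $L^r$.
\end{thma}

Thus $r$ may take any value in $(\frac12,\infty)$. Theorem 1 of \cite{CDR} bounds $T$ for $1\le r<2$, and it is remarked there that the method reaches $r>1-\eps$ for a small unspecified $\eps$. Later work has supplied new proofs of the smoothing inequality \cite{GL,HL}, other curves \cite{CG,HL}, and a three-dimensional analogue \cite{DFR}. To our knowledge none of it treats $r\ge2$, or $r$ close to $\frac12$. For the simpler one-dimensional operator $\mathrm{p.v.}\int f(x+t)g(x+t^2)\,dt/t$, the range $r>\frac12$ is due to Li and Xiao \cite{LX}. An $L^3\times L^3\to L^{3/2}$ bound for the flat triangular Hilbert transform, with $t$ in place of $t^2$, has recently been announced in \cite{OAI}; we do not use it.

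The restriction $r<2$ came from the twisted paraproduct. For a symbol $m$ on $\R^2$ put
\[
B_m(f,g)(x,y)=\iint m(\xi,\eta)\,\mathcal F_1f(\xi,y)\,\mathcal F_2g(x,\eta)\,e^{2\pi i(x\xi+y\eta)}\,d\xi\,d\eta,
\]
where $\mathcal F_\ell$ is the Fourier transform in the $\ell$th variable.

\begin{thma}\label{thm:twisted}
Let $\alpha,\beta$ be positive integers. Let $m_j$, $j\in\Z$, be smooth functions on $\R^2$ with
\[
m_j(0,0)=0,\qquad |\partial^\gamma m_j(\xi,\eta)|\le(1+|\xi|+|\eta|)^{-10}\quad\text{for }|\gamma|\le10,
\]
and let $B_j$ be the operator with symbol $m_j(2^{-\alpha j}\xi,2^{-\beta j}\eta)$. Then for all $p,q\in(1,\infty)$ and all test functions $f,g$,
\[
\Big\|\sup_{a\le b}\Big|\sum_{j=a}^bB_j(f,g)\Big|\Big\|_r\le C_{p,q,\alpha,\beta}\|f\|_p\|g\|_q .
\]
\end{thma}

By a partition of unity on anisotropic annuli, $B_m$ is therefore bounded $L^p\times L^q\to L^r$ for all $p,q\in(1,\infty)$, provided that $m$ is smooth away from the origin and
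\[
|\partial_\xi^k\partial_\eta^l m(\xi,\eta)|\lesssim(|\xi|^{1/\alpha}+|\eta|^{1/\beta})^{-\alpha k-\beta l}\qquad(k+l\le10).
\]
For $r<2$, such bounds were proved by Kova\v c \cite{Kov} when $\alpha=\beta$, answering a question of Demeter and Thiele \cite{DT}, and in \cite[Theorem 2]{CDR} in general. The case $r\ge2$ was open even for $\alpha=\beta=1$; see the recent discussion by Lin and Slav\'ikov\'a \cite{LS}.

\subsection{The maximal function and the endpoints}
Let
\[
M(f,g)(x,y)=\sup_{\rho>0}\frac1{2\rho}\int_{-\rho}^\rho|f(x+t,y)\,g(x,y+t^2)|\,dt .
\]

\begin{thma}\label{thm:max}
For all $p,q\in(1,\infty]$ one has $\|M(f,g)\|_r\le C_{p,q}\|f\|_p\|g\|_q$.
\end{thma}

This was proved for $r\ge1$ in \cite[Theorem 3]{CDR}. The next result shows that neither range can be enlarged. We interpret $L^{\infty,\infty}$ as $L^\infty$.

\begin{thma}\label{thm:sharp}
Let $1\le p,q\le\infty$ and $0<r\le\infty$ be arbitrary.
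\begin{enumerate}
\item $T$ is bounded $L^p\times L^q\to L^{r,\infty}$ on test functions if and only if \eqref{eq:holder} holds and $1<p,q<\infty$.
\item $M$ is bounded $L^p\times L^q\to L^{r,\infty}$ on test functions if and only if \eqref{eq:holder} holds and either $p,q>1$ or $\{p,q\}=\{1,\infty\}$.
\end{enumerate}
\end{thma}

Unboundedness of $T$ at $p=\infty$ or $q=\infty$ was noted in \cite{CDR}. At $p=1$ we reduce to the fact that Stein's quadratic Carleson operator is not of weak type $(1,1)$, which is due to Fragkos, Krause and Lacey \cite{FKL}. We include a short proof of it because the other endpoints use the same construction.

\subsection{An inequality at a single scale}
The range $r<1$ depends on the following estimate. Here $\E^{(\ell)}_K$ averages over dyadic intervals of length $2^{-K}$ in the $\ell$th variable.

\begin{thma}\label{thm:single}
For every $\eps>0$, every integer $K\ge1$ and all nonnegative $f,g\in L^1(\R^2)$,
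\[
\|A(\E^{(1)}_Kf,\E^{(2)}_Kg)\|_{1/2}\le C_\eps2^{\eps K}\|f\|_1\|g\|_1 .
\]
\end{thma}

Theorems \ref{thm:single} and \ref{thm:twisted} require different ideas.

For Theorem \ref{thm:single} we sort the points of the plane by the local densities of $f$ and $g$ at finitely many scales. On each piece, Fourier decay bounds the integral of $A(f,g)$ by a quantity attached to one dominant scale. The same estimate, applied at that scale, bounds the measure of the support of $A(f,g)$ by the reciprocal quantity. This argument is modelled on Vinh's incidence bound in finite fields \cite{Vinh} and on the high--low method of Guth, Solomon and Wang \cite{GSW}.

For Theorem \ref{thm:twisted} we pass to a martingale model, as in \cite{Kov}, and absorb the dual function into the measure. The conditional expectations in $x$ and in $y$ then cease to commute. Nevertheless, a variational problem posed on both filtrations at once has an almost monotone value. This controls a square function of the resolvent of the two projections. The term we need is the constant term of the resolvent. We extract it by a finite difference, using a weighted form of Kova\v c's four-cycle energy to bound the remainder. Resolvents play a related role in the theory of triangular truncation \cite{GK}.

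\subsection*{Structure of the paper}
\begin{itemize}
\item \S\ref{sec:red} deduces Theorems \ref{thm:main} and \ref{thm:max} from Theorems \ref{thm:twisted} and \ref{thm:single} and the smoothing inequality of \cite{CDR}.
\item \S\ref{sec:single} contains the proof of Theorem \ref{thm:single}.
\item \S\ref{sec:smooth} contains the proof of Theorem \ref{thm:twisted}. Its main step is Lemma \ref{lem:key}.
\item \S\ref{sec:end} gives the counterexamples for Theorem \ref{thm:sharp}.
\item \S\ref{sec:open} lists questions that remain.
\end{itemize}

\subsection*{Notation}
Test functions are elements of $C_c^\infty$. Fix a smooth even $\varphi$ with $\one_{[-1,1]}\le\varphi\le\one_{[-2,2]}$, and let $\psi=\varphi-\varphi(2\,\cdot)\ge0$. The operators $S_j$ and $\Delta_j$ on $\R$ have symbols $\varphi(2^{-j}\cdot)$ and $\psi(2^{-j}\cdot)$. We write $\E_j$ for the average over dyadic intervals of length $2^{-j}$, and $\cM$ for the Hardy--Littlewood maximal operator. A superscript $(\ell)$ means that an operator acts in the $\ell$th variable, and $*_\ell$ is convolution in that variable. Mean values are written $\fint$. We put $\omega_j(u)=2^j(1+2^j|u|)^{-2}$. Implicit constants may depend on exponents and on fixed parameters such as $\eps,\alpha,\beta$.

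\section{Reductions}\label{sec:red}

\subsection{Quoted results}
Let $\chi(t)$ be either $\psi(t)/t$ or $\psi(t)$, and put
\[
T_j^\chi(f,g)(x,y)=\int f(x+t,y)\,g(x,y+t^2)\,2^j\chi(2^jt)\,dt .
\]
Let $\fF$ be the set of $k\in\Z^2$ with $|k_1-k_2|\le100$ and $K:=\max(k_1,k_2)\ge1$. Besides textbook material we use three results.

\begin{quoted}[{\cite[Theorem 5 with \S2.3 and \S2.6]{CDR}}]\label{q:smooth}
There is $\sigma>0$ such that for both choices of $\chi$, all $j\in\Z$ and all $k\in\fF$,
\[
\|T_j^\chi(\Delta^{(1)}_{j+k_1}f,\Delta^{(2)}_{2j+k_2}g)\|_1\lesssim2^{-\sigma K}\|f\|_2\|g\|_2 .
\]
\end{quoted}

\begin{quoted}[\cite{JSW}; see also \cite{Kov}]\label{q:jsw}
For $1<p<\infty$ and $h\in L^p(\R)$,
\[ \Big\|\Big(\sum_{j\in\Z}|S_jh-\E_jh|^2\Big)^{1/2}\Big\|_p\lesssim\|h\|_p .\]
\end{quoted}

\begin{quoted}[\cite{GLLZ}]\label{q:interp}
Let $U$ be sublinear in each of two arguments. Suppose that it is bounded $L^{p_i}\times L^{q_i}\to L^{r_i,\infty}$ with norm $C_i$ for $i=1,2,3$, where the exponents satisfy \eqref{eq:holder} and the points $(1/p_i,1/q_i)\in(0,1)^2$ are not collinear. If $(1/p,1/q)$ is their convex combination with weights $\theta_i>0$, then $U$ is bounded $L^p\times L^q\to L^r$ with norm $\lesssim\prod_iC_i^{\theta_i}$.
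\end{quoted}

We verify weak type bounds at a single level. If $U\ge0$ is homogeneous in each argument and
\begin{equation}\label{eq:level}
|\{U(f,g)>C_0\}|\le C_1(\|f\|_p^p+\|g\|_q^q)\quad\text{for all }f,g,
\end{equation}
then $U$ is bounded $L^p\times L^q\to L^{r,\infty}$ with norm at most $C_0(2C_1)^{1/r}$. To see this, normalize $\|f\|_p=\|g\|_q=1$ and apply \eqref{eq:level} to $s^{1/p}f$ and $s^{1/q}g$ for each $s>0$.

\subsection{Splitting the symbol}
We use the decomposition of \cite[\S2]{CDR}. The operator $T_j^\chi$ has symbol $\mu(2^{-j}\xi,2^{-2j}\eta)$, where $\mu(\xi,\eta)=\int e^{2\pi i(t\xi+t^2\eta)}\chi(t)\,dt$. Put
\[
\Theta(\xi,\eta)=\sum_{k\in\fF}\psi(2^{-k_1}\xi)\psi(2^{-k_2}\eta),\qquad m=(1-\Theta)\mu .
\]
The function $\Theta$ has bounded derivatives and vanishes near the origin. It equals $1$ where $|\xi|\ge4$ and $2^{-10}\le|\xi/\eta|\le2^{10}$. Hence for large $(\xi,\eta)$ in the support of $1-\Theta$, and $t$ in the support of $\chi$, we have $|\xi+2t\eta|\gtrsim|\xi|+|\eta|$. Integration by parts shows that $m$ is a Schwartz function. Also $m(0,0)=\int\chi$. With $B_j$ the operator with symbol $m(2^{-j}\xi,2^{-2j}\eta)$, we obtain for test functions
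\begin{equation}\label{eq:split}
\sum_j|T_j^\chi(f,g)-B_j(f,g)|\le\sum_{k\in\fF}U_k(f,g),
\end{equation}
where
\[
U_k(f,g)=\sum_j|T_j^\chi(\Delta^{(1)}_{j+k_1}f,\Delta^{(2)}_{2j+k_2}g)| .
\]

\begin{proposition}\label{prop:high}
For $p,q\in(1,\infty)$ there is $c>0$ such that $\|U_k(f,g)\|_r\lesssim2^{-cK}\|f\|_p\|g\|_q$ for all $k\in\fF$.
\end{proposition}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:max}]
Let $p,q\in(1,\infty)$. The functional $\|\cdot\|_r^{\min(1,r)}$ is subadditive, so Proposition \ref{prop:high} bounds the $L^r$ norm of \eqref{eq:split} by $C\|f\|_p\|g\|_q$.

Take $\chi=\psi$. For nonnegative test functions, $M(f,g)\lesssim\sup_jT_j^\psi(f,g)$. Since $m$ is Schwartz, $|B_j(f,g)|\lesssim\cM^{(1)}f\cdot\cM^{(2)}g$. This gives the bound for $M$, which extends to $L^p\times L^q$ by Fatou's lemma. The cases $p=\infty$ and $q=\infty$ follow from
\begin{equation}\label{eq:Mtriv}
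M(f,g)\lesssim\min\big(\|g\|_\infty\cM^{(1)}f,\ \|f\|_\infty\cM^{(2)}g\big).
\end{equation}

Take $\chi(t)=\psi(t)/t$. Comparing sharp and smooth cutoffs gives
\[
T_*(f,g)\lesssim M(f,g)+\sup_{a\le b}\Big|\sum_{j=a}^bT_j^\chi(f,g)\Big| .
\]
Now $m(0,0)=0$, so Theorem \ref{thm:twisted} and \eqref{eq:split} bound $T_*$ on test functions. Each truncated integral is dominated by a multiple of $M(f,g)$, so the bound extends to $L^p\times L^q$ by density. The principal value exists everywhere for test functions, and the maximal inequality then gives its existence almost everywhere in general.
\end{proof}

\subsection{High frequencies}
We prove Proposition \ref{prop:high}. We may restrict $j$ to a finite set. Write
\[
A_j(f,g)(x,y)=2^j\int_{1/2\le2^j|t|\le2}f(x+t,y)\,g(x,y+t^2)\,dt,
\]
so that $|T_j^\chi(f,g)|\lesssim A_j(|f|,|g|)$.

Theorem \ref{q:smooth}, the Cauchy--Schwarz inequality in $j$ and Plancherel's theorem give
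\begin{equation}\label{eq:decay}
\|U_k(f,g)\|_1\lesssim2^{-\sigma K}\|f\|_2\|g\|_2 .
\end{equation}
It suffices to show that for all $p,q\in(1,\infty)$ and $\eps>0$,
\begin{equation}\label{eq:Ulevel}
|\{U_k(f,g)>1\}|\lesssim2^{\eps K}\mathfrak n,\qquad \mathfrak n:=\|f\|_p^p+\|g\|_q^q .
\end{equation}
Indeed, by \eqref{eq:level} this gives weak type bounds with arbitrarily small exponential loss throughout $(0,1)^2$. Every point of $(0,1)^2$ other than $(\frac12,\frac12)$ is interior to a triangle in $(0,1)^2$ with one vertex at $(\frac12,\frac12)$. So Theorem \ref{q:interp} and \eqref{eq:decay} complete the proof.

We first note that, uniformly in $k$,
\begin{equation}\label{eq:Us}
\|U_k(f,g)\|_{s/2}\lesssim\|f\|_s\|g\|_s\qquad(2\le s<\infty).
\end{equation}
By the Cauchy--Schwarz inequality in $t$ and $j$,
\[
U_k(f,g)^2\lesssim\sum_jA_j(|\Delta^{(1)}_{j+k_1}f|^2,1)\cdot\sum_jA_j(1,|\Delta^{(2)}_{2j+k_2}g|^2).
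\]
The adjoints of $A_j(\cdot,1)$ and $A_j(1,\cdot)$ are dominated by $\cM^{(1)}$ and $\cM^{(2)}$. Hence \eqref{eq:Us} follows by duality in $L^{s/2}$ and the Littlewood--Paley inequality.

To prove \eqref{eq:Ulevel} we use Bernicot's fiberwise Calder\'on--Zygmund decomposition \cite{Ber}. For each $y$, select the maximal dyadic intervals $I$ with $\fint_I|f(x,y)|\,dx>1$. Their total length is at most $\|f(\cdot,y)\|_p^p$. Let $f^\circ$ be obtained from $f$ by averaging over each selected interval, and let $b_l$ be the restriction of $f-f^\circ$ to the selected intervals of length $2^{-l}$. Then
\[
|f^\circ|\le2,\qquad\|f^\circ\|_p\le\|f\|_p,\qquad\sum_l\|b_l\|_1\le4\|f\|_p^p .
\]
Decompose $g=g^\circ+\sum_lb_l'$ in the same way in the second variable. Let $Z$ be the union of all selected horizontal and vertical segments, each dilated by $20$ about its center. Then $|Z|\le20\mathfrak n$.

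Put $c_n=2^n$ for $n<0$, $c_n=1$ for $0\le n\le K$, and $c_n=2^{K-n}$ for $n>K$. For $(x,y)\notin Z$ and $|t|\le2^{1-j}$ we have
\begin{align*}
|\Delta^{(1)}_{j+k_1}b_l(x+t,y)|&\lesssim c_{l-j}\,(|b_l|*_1\omega_{j+K})(x+t,y),\\
|\Delta^{(2)}_{2j+k_2}b'_l(x,y+t^2)|&\lesssim c_{l-2j}\,(|b'_l|*_2\omega_{2j+K})(x,y+t^2).
\end{align*}
Consider the first line. If $l<j$, then $x+t$ has distance at least $2^{-l}$ from the selected intervals of length $2^{-l}$, and we use the decay of the kernel. If $l>j+K$, we use that $b_l$ has mean zero on each such interval. In the remaining range no gain is claimed. The second line is proved in the same way. Define
\[
F_j=\sum_lc_{l-j}|b_l|*_1\omega_{j+K},\qquad G_j=\sum_lc_{l-2j}|b_l'|*_2\omega_{2j+K}.
\]
Then $\sum_j(\|F_j\|_1+\|G_j\|_1)\lesssim K\mathfrak n$, and outside $Z$,
\[
U_k(f,g)\lesssim U_k(f^\circ,g^\circ)+\sum_j\big(A_j(F_j,1)+A_j(1,G_j)\big)+\sum_jA_j(F_j,G_j).
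\]

Let $s=\max(p,q,2)$. By \eqref{eq:Us}, the first term satisfies
\[
\int U_k(f^\circ,g^\circ)^{s/2}\lesssim\|f^\circ\|_s^s+\|g^\circ\|_s^s\lesssim\mathfrak n .
\]
The second term has integral $O(K\mathfrak n)$. For the third, note that $\omega_n$ varies by a factor of at most $4$ on intervals of length $2^{-n}$. Thus $F_j\le4\E^{(1)}_{j+K}F_j$ and $G_j\le4\E^{(2)}_{2j+K}G_j$. Theorem \ref{thm:single} and parabolic rescaling give
\[
\int\Big(\sum_jA_j(F_j,G_j)\Big)^{1/2}\lesssim2^{\eps K/2}\sum_j\|F_j\|_1^{1/2}\|G_j\|_1^{1/2}\lesssim2^{\eps K}\mathfrak n .
\]
Chebyshev's inequality now yields \eqref{eq:Ulevel}. \qed

\section{A single-scale inequality}\label{sec:single}

Here we prove Theorem \ref{thm:single}.

\subsection{The integral of the average}
Curvature enters only through the next lemma.

\begin{lemma}\label{lem:L1}
For nonnegative $F,G\in L^2(\R^2)$,
\[
\int A(F,G)\lesssim\sum_{n\ge0}2^{-n/2}\|\E_n^{(1)}F\|_2\|\E_n^{(2)}G\|_2 .
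\]
\end{lemma}

\begin{proof}
The left side equals $\int_{1/2\le|t|\le2}\int_{\R^2}F(z)G(z+(-t,t^2))\,dz\,dt$. By Plancherel's theorem and van der Corput's lemma, it is at most a constant times
\[
\iint\frac{|\widehat F||\widehat G|}{(1+|\xi|+|\eta|)^{1/2}}\,d\xi\,d\eta\lesssim\sum_{n\ge0}2^{-n/2}\|\widehat F\one_{|\xi|\le2^n}\|_2\|\widehat G\one_{|\eta|\le2^n}\|_2 .
\]
The function $\kappa_n=2^{n+2}\one_{[0,2^{-n-2}]}$ satisfies $|\widehat{\kappa_n}(\xi)|\ge\frac12$ for $|\xi|\le2^n$. Since $F\ge0$,
\[
(F*_1\kappa_n)(x,y)\le4\E^{(1)}_nF(x,y)+4\E_n^{(1)}F(x-2^{-n},y).
\]
Hence $\|\widehat F\one_{|\xi|\le2^n}\|_2\lesssim\|\E_n^{(1)}F\|_2$, and likewise for $G$.
\end{proof}

The norms $\|\E_n^{(1)}F\|_2$ increase with $n$. Grouping the terms into blocks of length $L\ge1$, we find that if $F=\E^{(1)}_{jL}F$ and $G=\E^{(2)}_{jL}G$ for some $j\ge0$, then
\begin{equation}\label{eq:blocks}
\int A(F,G)\lesssim2^{L/2}\sum_{i=0}^j2^{-iL/2}\|\E^{(1)}_{iL}F\|_2\|\E^{(2)}_{iL}G\|_2 .
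\end{equation}

\subsection{Sorting by density}
Fix a large integer $N$, on which constants may depend. We may assume $f=\E^{(1)}_Kf$ and $g=\E^{(2)}_Kg$. After increasing $K$ by less than $N$, we may also assume $K=NL$ with $L$ an integer. We will show that
\begin{equation}\label{eq:goal}
\int A(f,g)^{1/2}\lesssim K^{2N+2}2^{L/2}\|f\|_1^{1/2}\|g\|_1^{1/2}.
\end{equation}
This implies the theorem, because $N$ is arbitrary.

On a unit square of the integer grid, $A(f,g)$ depends only on the restrictions of $f$ and $g$ to the concentric square of side $9$. By the Cauchy--Schwarz inequality over the squares, we may suppose that $f,g$ are supported in $[-4,5)^2$, and then that $\|f\|_1=\|g\|_1=1$. The quantity $\int A(f,g)^{1/2}$ is subadditive in each function.

Write $\bar f(y)=\int f(x,y)\,dx$ and $\bar g(x)=\int g(x,y)\,dy$. Since $g(x,y)\le2^K\bar g(x)$, we have $A(f,g)(x,y)\le2^K\bar f(y)\bar g(x)$. Therefore
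\begin{equation}\label{eq:trivial}
\int A(f,g)^{1/2}\le2^{K/2}\int\bar f^{1/2}\int\bar g^{1/2},
\end{equation}
and each of the two integrals on the right is at most $3$.

Let $f'$ be the restriction of $f$ to the set where $\E^{(1)}_{iL}f\notin[2^{-K},2^{2K})$ for some $0\le i\le N$. The lines with $\bar f(y)\ge2^K$ contribute at most $2^{-K/2}$ to $\int\overline{f'}^{\,1/2}$. On every other line all these averages are less than $2^{2K}$, so there $\overline{f'}(y)\le9(N+1)2^{-K}$. Thus \eqref{eq:trivial}, applied to $f'$, shows that $f'$ contributes $O(1)$ to \eqref{eq:goal}. The corresponding part of $g$ is handled in the same way.

Given powers of two $a_0,\dots,a_N,b_0,\dots,b_N$ in $[2^{-K},2^{2K})$, define for $0\le j\le N$
\begin{align*}
X_j&=\{a_i\le\E^{(1)}_{iL}f<2a_i\text{ for all }0\le i\le j\},\\
Y_j&=\{b_i\le\E^{(2)}_{iL}g<2b_i\text{ for all }0\le i\le j\}.
\end{align*}
There are $(3K)^{2N+2}$ choices of these numbers. So it remains to prove, for each choice, that
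\begin{equation}\label{eq:piece}
\int H^{1/2}\lesssim2^{L/2},\qquad\text{where }H=A(f\one_{X_N},g\one_{Y_N}).
\end{equation}

\subsection{The dominant scale}
The set $X_j$ is a union of horizontal dyadic segments of length $2^{-jL}$. For $i\le j$, the function $\E^{(1)}_{iL}(f\one_{X_j})$ is bounded by $2a_i$ and has integral at most $1$. Moreover $\one_{X_j}\le a_j^{-1}\E^{(1)}_{jL}(f\one_{X_j})$. Consequently
\begin{equation}\label{eq:L2}
\|\E^{(1)}_{iL}(f\one_{X_j})\|_2\le(2a_i)^{1/2},\qquad\|\E^{(1)}_{iL}\one_{X_j}\|_2\le a_j^{-1}(2a_i)^{1/2}\qquad(i\le j).
\end{equation}
The analogous bounds hold for $g$ and $Y_j$. Choose $j$ so that
\[
\tau:=2^{-jL}a_jb_j=\max_{0\le i\le N}2^{-iL}a_ib_i .
\]
By \eqref{eq:blocks} and \eqref{eq:L2}, both used with $N$ in place of $j$,
\begin{equation}\label{eq:mass}
\int H\lesssim2^{L/2}\tau^{1/2}.
\end{equation}

Next we bound the support of $H$. Let $X_j^*$ be the union of $X_j$ and its translates by $(\pm2^{-jL},0)$, and define $Y_j^*$ using $(0,\pm2^{-jL})$. The second bound in \eqref{eq:L2} holds for $X_j^*$ up to a constant factor, and similarly for $Y_j^*$.

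If $H(x,y)>0$, there is $t$ with $\frac12\le|t|\le2$ such that $(x+t,y)\in X_j$ and $(x,y+t^2)\in Y_j$. Whenever $\frac12\le|t'|\le2$ and $|t'-t|\le2^{-jL-2}$, it follows that $(x+t',y)\in X_j^*$ and $(x,y+t'^2)\in Y_j^*$. Hence $A(\one_{X_j^*},\one_{Y_j^*})(x,y)\ge2^{-jL-2}$. By \eqref{eq:blocks} and \eqref{eq:L2},
\begin{equation}\label{eq:supp}
|\{H>0\}|\le2^{jL+2}\int A(\one_{X_j^*},\one_{Y_j^*})\lesssim\frac{2^{jL}}{a_jb_j}\,2^{L/2}\tau^{1/2}=2^{L/2}\tau^{-1/2}.
\end{equation}
Since $(\int H^{1/2})^2\le|\{H>0\}|\int H$, the product of \eqref{eq:mass} and \eqref{eq:supp} gives \eqref{eq:piece}. This proves Theorem \ref{thm:single}. \qed

\section{The smooth part}\label{sec:smooth}

Here we prove Theorem \ref{thm:twisted}. Throughout this section
\[
f_k=\E^{(1)}_{\alpha k}f,\qquad g_k=\E^{(2)}_{\beta k}g,\qquad df_k=f_k-f_{k-1},\qquad dg_k=g_k-g_{k-1}.
\]
The model operator is
\[
\Pi(f,g)=\sup_{a<b}\Big|\sum_{k=a+1}^bf_{k-1}\,dg_k\Big| .
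\]

\begin{proposition}\label{prop:model}
For all $p,q\in(1,\infty)$ one has $\|\Pi(f,g)\|_r\lesssim\|f\|_p\|g\|_q$.
\end{proposition}

\subsection{Passage to the model}
We deduce Theorem \ref{thm:twisted} from Proposition \ref{prop:model}. The use of Theorem \ref{q:jsw} for this purpose comes from \cite{Kov}. We may assume that only finitely many $m_j$ are nonzero.

Call a family of symbols $\mu_j$ on $\R$ \emph{admissible} if
\[
|\xi^a\mu_j^{(a)}(\xi)|\lesssim\min(|\xi|,|\xi|^{-1})\qquad(a=0,1,2),
\]
uniformly in $j$. If such a symbol is smoothly localized to $|\xi|\asymp2^l$, its kernel is $O(2^{-|l|}\omega_l)$. Hence the multiplier operators $\mu_j(2^{-\beta j}D)$ satisfy
\[
|\mu_j(2^{-\beta j}D)h|\lesssim\sum_l2^{-|l|}\cM\Delta_{\beta j+l}h .
\]
By the Fefferman--Stein and Littlewood--Paley inequalities, they map $L^q$ to $L^q(\ell^2)$ for $1<q<\infty$. Their sum is a Mikhlin multiplier.

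Write
\[
m_j(\xi,\eta)=\varphi(\xi)m_j(0,\eta)+m_j(\xi,0)\varphi(\eta)+\rho_j(\xi,\eta).
\]
The function $\rho_j$ vanishes on both axes, so for $a,b\le2$,
\[
|\xi^a\eta^b\partial_\xi^a\partial_\eta^b\rho_j|\lesssim\min(|\xi|,|\xi|^{-1})\min(|\eta|,|\eta|^{-1}).
\]
Its contribution to $|B_j(f,g)|$ is therefore at most a constant times
\[
\sum_{l,l'}2^{-|l|-|l'|}\,\cM^{(1)}\Delta^{(1)}_{\alpha j+l}f\cdot\cM^{(2)}\Delta^{(2)}_{\beta j+l'}g .
\]
The sum of these expressions over $j$ is bounded in $L^r$ by the Cauchy--Schwarz inequality and the square function estimates just used.

The other two terms are symmetric, so we treat the first. The symbols $\mu_j=m_j(0,\cdot)$ are admissible. Let $G_j=\mu_j(2^{-\beta j}D_y)g$ and $\tilde g=\sum_jG_j$, so that $\|\tilde g\|_q\lesssim\|g\|_q$. We must bound the partial sums of $\sum_jS^{(1)}_{\alpha j}f\cdot G_j$. We have $\sum_{i\le j}G_i-S^{(2)}_{\beta j}\tilde g=\nu_j(2^{-\beta j}D_y)g$, where
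\[
\nu_j(\eta)=(1-\varphi(\eta))\sum_{i\le j}\mu_i(2^{\beta(j-i)}\eta)-\varphi(\eta)\sum_{i>j}\mu_i(2^{\beta(j-i)}\eta).
\]
This family is again admissible. Together with Theorem \ref{q:jsw} and the martingale square function inequality, this shows that
\[
S^{(1)}_{\alpha j}f=f_{j-1}+e_j,\qquad\sum_{i\le j}G_i=\tilde g_j+e'_j,
\]
with $\|(e_j)\|_{L^p(\ell^2)}\lesssim\|f\|_p$ and $\|(e'_j)\|_{L^q(\ell^2)}\lesssim\|g\|_q$. Here $\tilde g_j=\E^{(2)}_{\beta j}\tilde g$. Summation by parts gives
\[
\sum_{j=a+1}^bS^{(1)}_{\alpha j}f\cdot G_j=\sum_{j=a+1}^bf_{j-1}\,d\tilde g_j+\sum_{j=a+1}^b(e_jG_j-e_j'\,df_j)+f_be'_b-f_ae'_a .
\]
The first sum is dominated by $\Pi(f,\tilde g)$. The other terms are dominated, uniformly in $a$ and $b$, by products of square functions and maximal functions. H\"older's inequality completes the reduction.

\subsection{A distributional estimate}
We turn to Proposition \ref{prop:model}. By monotone convergence and anisotropic dilation, it suffices to bound
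\[
\Pi_N(f,g)=\max_{1\le n\le N}\Big|\sum_{k=1}^nf_{k-1}\,dg_k\Big|
\]
uniformly in $N$, for real-valued $f$ and $g$. This operator acts separately on each unit square of the integer grid. By H\"older's inequality over the squares, we may work on $\Omega=[0,1)^2$.

\begin{lemma}\label{lem:key}
Let $|f|,|g|\le1$ on $\Omega$. Let $E\subset\Omega$ and $\nu:E\to\{1,\dots,N\}$ be measurable. Suppose that $0<\delta\le1$ and
\begin{equation}\label{eq:delta}
\delta(\|f\|_2^2+\|g\|_2^2)\le|E| .
\end{equation}
Then for every $\eps>0$,
\[
\Big|\int_E\sum_{k=1}^\nu f_{k-1}\,dg_k\Big|\le C_\eps\delta^{-\eps}|E|,
\]
where $C_\eps$ does not depend on $N$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:model} from Lemma \ref{lem:key}]
First let $|f|,|g|\le1$, and put $\mathfrak m=\|f\|_2^2+\|g\|_2^2$. Fix a sign. Let $E$ be the set where $\pm\sum_{k=1}^nf_{k-1}dg_k>\lambda$ for some $n\le N$, and let $\nu$ be the least such $n$. If $|E|>0$, the lemma with $\delta=\min(1,|E|/\mathfrak m)$ gives $\lambda\le C_\eps\delta^{-\eps}$. For $\lambda>C_\eps$ this forces $|E|\le(C_\eps/\lambda)^{1/\eps}\mathfrak m$. So for each $L<\infty$ there is $\lambda_L$ such that
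\begin{equation}\label{eq:tail}
|\{\Pi_N(f,g)>\lambda\}|\lesssim_L\lambda^{-L}(\|f\|_2^2+\|g\|_2^2)\qquad(\lambda\ge\lambda_L).
\end{equation}

Write $f=\sum_{i\ge0}2^{-i}f^i$, where $f^i=2^if\one_{\{2^{-i-1}<|f|\le2^{-i}\}}$. Then $|f^i|\le1$ and $\|f^i\|_2^2\lesssim2^{ip}\|f\|_p^p$. Decompose $g$ in the same way. Wherever $\Pi_N(f^i,g^j)\le\lambda_L2^{(i+j)/2}$ for all $i$ and $j$, we have $\Pi_N(f,g)\le12\lambda_L$. Taking $L>2\max(p,q)$ in \eqref{eq:tail}, we get
\begin{equation}\label{eq:bounded}
\begin{aligned}
|\{\Pi_N(f,g)>12\lambda_L\}|&\lesssim\sum_{i,j\ge0}2^{-L(i+j)/2}\big(2^{ip}\|f\|_p^p+2^{jq}\|g\|_q^q\big)\\
&\lesssim\|f\|_p^p+\|g\|_q^q .
\end{aligned}
\end{equation}

Now let $f\in L^p$ and $g\in L^q$ be arbitrary. Let $\tau$ be the least $k\ge0$ with $\E^{(1)}_{\alpha k}|f|>1$, and put
\[
f^\circ=f\one_{\{\tau=\infty\}}+\sum_{k\ge1}f_k\one_{\{\tau=k\}} .
\]
Then $|f^\circ|\le2^\alpha$, $\|f^\circ\|_p\le\|f\|_p$ and $|\{\tau<\infty\}|\le\|f\|_p^p$. On $\{\tau=\infty\}$ we have $f^\circ_k=f_k$ for all $k\ge0$. Define $g^\circ$ analogously. Then $\Pi_N(f,g)=\Pi_N(f^\circ,g^\circ)$ outside a set of measure at most $\|f\|_p^p+\|g\|_q^q$.

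Applying \eqref{eq:bounded} to $2^{-\alpha}f^\circ$ and $2^{-\beta}g^\circ$, we obtain \eqref{eq:level} for $\Pi_N$ and all $p,q\in(1,\infty)$. Theorem \ref{q:interp} gives the strong type bounds.
\end{proof}

The rest of this section proves Lemma \ref{lem:key}.

\subsection{A change of measure}
For $1\le k\le N+1$ define
\[
W_k=\delta+\one_{\{z\in E\,:\,\nu(z)\ge k\}} .
\]
Then
\begin{equation}\label{eq:W}
\delta\le W_k\le2,\qquad W_{N+1}=\delta,\qquad\sum_{k=1}^N\|W_k-W_{k+1}\|_1=|E| .
\end{equation}
Write $\langle u,v\rangle_k=\int_\Omega uvW_k$, with norm $\|\cdot\|_{(k)}$. Let $\cX_k$ and $\cY_k$ be the ranges of $\E^{(1)}_{\alpha k}$ and $\E^{(2)}_{\beta k}$ in real $L^2(\Omega)$. Let
\[
Q_k,\quad P_k,\quad P_k^+\qquad\text{be the projections onto}\qquad\cX_{k-1},\quad\cY_{k-1},\quad\cY_k,
\]
each orthogonal with respect to $\langle\cdot,\cdot\rangle_k$. For example,
\[
Q_ku=\frac{\E^{(1)}_{\alpha(k-1)}(uW_k)}{\E^{(1)}_{\alpha(k-1)}W_k}.
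\]
All three are conditional expectations, so they are contractions on $L^\infty$. Put $D_k=P_k^+-P_k$. Sums over $k$ now run from $1$ to $N$.

Fix a large $s>2$. By \eqref{eq:delta}, both $\|f\|_s$ and $\|g\|_s$ are at most $(|E|/\delta)^{1/s}$. Suppose that $u_k\in\cX_{k-1}$ and $|u_k|\le2$. Then $\int u_k\,df_k=0$. By the inequalities of Burkholder and Doob for martingale transforms,
\begin{equation}\label{eq:drift}
\Big|\sum_k\langle u_k,df_k\rangle_k\Big|=\Big|\int_E\sum_{k\le\nu}u_k\,df_k\Big|\lesssim|E|^{1-1/s}\|f\|_s\le\delta^{-1/s}|E| .
\end{equation}
The same holds with $\cY_{k-1}$ and $dg_k$ in place of $\cX_{k-1}$ and $df_k$. The square function inequality gives
\begin{equation}\label{eq:dg}
\sum_k\|dg_k\|_{(k)}^2\le\delta\|g\|_2^2+\int_E\sum_k|dg_k|^2\lesssim\delta^{-2/s}|E| .
\end{equation}

Since $dg_k\in\cY_k$, we have $\langle f_{k-1},dg_k\rangle_k=\langle P_k^+f_{k-1},dg_k\rangle_k$. Therefore
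\[
\int_E\sum_{k\le\nu}f_{k-1}\,dg_k=\sum_k\langle D_kf_{k-1},dg_k\rangle_k+\sum_k\langle P_kf_{k-1},dg_k\rangle_k-\delta\sum_k\int f_{k-1}\,dg_k .
\]
The second sum is $O(\delta^{-1/s}|E|)$ by the version of \eqref{eq:drift} for $g$. In the third, the mutually orthogonal projections $\E^{(2)}_{\beta k}-\E^{(2)}_{\beta(k-1)}$ commute with the averages in $x$. So that term is at most $\delta\|f\|_2\|g\|_2\le|E|$ in absolute value. In view of \eqref{eq:dg}, Lemma \ref{lem:key} will follow once we show, for every $\eps>0$,
\begin{equation}\label{eq:target}
\sum_k\|D_kf_{k-1}\|_{(k)}^2\lesssim_\eps\delta^{-\eps}|E| .
\end{equation}

\subsection{The resolvent}
For $0\le\zeta\le\frac12$ and $1\le k\le N+1$, set
\[
u_k(\zeta)=\sum_{i\ge0}\zeta^i(Q_kP_k)^if_{k-1}.
\]
Then $u_k(\zeta)\in\cX_{k-1}$ and $|u_k(\zeta)|\le2$.

\begin{lemma}\label{lem:res}
For $0<\zeta\le\frac12$,
\[ \sum_k\|D_ku_k(\zeta)\|_{(k)}^2\lesssim\zeta^{-1}\delta^{-1/s}|E| .\]
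\end{lemma}

\begin{proof}
Write $u_k=u_k(\zeta)$ and $z=\sqrt\zeta$. Consider
\[
J_k(u,v)=\int_\Omega(2f_{k-1}u+2zuv-u^2-v^2)\,W_k,\qquad V_k=\sup_{\cX_{k-1}\times\cY_{k-1}}J_k .
\]
The functional $J_k$ is concave because $z<1$. Its critical point equations on $\cX_{k-1}\times\cY_{k-1}$ are $v=zP_ku$ and $u=f_{k-1}+zQ_kv$. They are solved by $(u_k,zP_ku_k)$. Hence
\[
V_k=J_k(u_k,zP_ku_k)=\langle f_{k-1},u_k\rangle_k .
\]
In particular $V_1\ge J_1(0,0)=0$, and $V_{N+1}\le2\delta\|f\|_2^2\le2|E|$.

Put $v_k=zP_k^+u_k$. Since $\|P_k^+u_k\|_{(k)}^2=\|P_ku_k\|_{(k)}^2+\|D_ku_k\|_{(k)}^2$, we have
\[
J_k(u_k,v_k)=V_k+\zeta\|D_ku_k\|_{(k)}^2 .
\]
The pair $(u_k,v_k)$ lies in $\cX_k\times\cY_k$, so it competes in the supremum defining $V_{k+1}$. To pass from $J_k$ to $J_{k+1}$, replace first $f_{k-1}$ by $f_k$, and then $W_k$ by $W_{k+1}$. As $|u_k|,|v_k|\le2$, this gives
\[
V_{k+1}\ge V_k+\zeta\|D_ku_k\|_{(k)}^2+2\langle u_k,df_k\rangle_k-20\|W_k-W_{k+1}\|_1 .
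\]
Sum over $k$, and apply \eqref{eq:W} and \eqref{eq:drift}.
\end{proof}

\subsection{The four-cycle energy}
The next lemma bounds every Taylor coefficient of $D_ku_k(\zeta)$ except the constant one. It loses a power of $\delta$, but the same power for all coefficients.

\begin{lemma}\label{lem:cycle}
If $\phi_k\in\cY_{k-1}$ and $|\phi_k|\le1$, then
\[ \sum_k\|D_kQ_k\phi_k\|_{(k)}^2\lesssim\delta^{-6}|E| .\]
\end{lemma}

\begin{proof}
Let $W$ be any weight with $\delta\le W\le2$. For dyadic intervals $I,J\subset[0,1)$ put
\begin{gather*}
w_I(y)=\fint_IW(x,y)\,dx,\qquad n_I(y,y')=\fint_IW(x,y)W(x,y')\,dx,\\
\Gamma_{I,J}(x,x')=\fint_J\frac{W(x,y)W(x',y)}{w_I(y)}\,dy,\qquad\Gamma^0_J(x,x')=\fint_JW(x,y)W(x',y)\,dy .
\end{gather*}
On $[\delta,2]^2\times[0,4]$ define
\[
\Psi(w,w',n)=\frac{n^2}{ww'}+100\delta^{-4}(w^2+w'^2+n^2).
\]
The Hessian of the first term has entries bounded by $32\delta^{-4}$. So $\Psi$ is convex, and its gradient is $O(\delta^{-4})$. Define
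\begin{equation}\label{eq:e1}
e(I,J)=\fint_J\fint_J\Psi\big(w_I(y),w_I(y'),n_I(y,y')\big)\,dy\,dy' .
\end{equation}
By Fubini's theorem we also have
\begin{equation}\label{eq:e2}
e(I,J)=\fint_{I\times I}\Gamma_{I,J}^2+100\delta^{-4}\Big(2\fint_Jw_I^2+\fint_{I\times I}(\Gamma_J^0)^2\Big).
\end{equation}
Say that $I\times J$ has level $k$ if $|I|=2^{-\alpha k}$ and $|J|=2^{-\beta k}$. Let $\cE_k(W)$ be the sum of $|I||J|\,e(I,J)$ over the rectangles of level $k$ in $\Omega$.

We pass from level $k-1$ to level $k$ in two steps. First split each $J$ into intervals $J'$. The functions $\Gamma_{I,J}$ and $\Gamma^0_J$ are the means of the functions $\Gamma_{I,J'}$ and $\Gamma^0_{J'}$. So by \eqref{eq:e2} the energy increases by at least the variance of the $\Gamma_{I,J'}$. Then split each $I$. By \eqref{eq:e1} and Jensen's inequality, the energy does not decrease. Thus
\begin{equation}\label{eq:gain}
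\cE_k(W)-\cE_{k-1}(W)\ge\sum_{I\times J\text{ of level }k-1}\ \sum_{J'\subset J}|I||J'|\fint_{I\times I}(\Gamma_{I,J'}-\Gamma_{I,J})^2 .
\end{equation}
Formula \eqref{eq:e1} also gives
\begin{equation}\label{eq:lip}
|\cE_k(W)-\cE_k(W')|\lesssim\delta^{-4}\|W-W'\|_1 .
\end{equation}
For the constant weight $\delta$, the energy $\cE_k(\delta)$ does not depend on $k$.

Now take $W=W_k$, and let $I\times J$ have level $k-1$. On this rectangle $\phi_k$ is a function of $x$ alone. Inserting the formulas for the projections gives, for $(x,y)\in I\times J$,
\[
P_kQ_k\phi_k(x,y)=\frac{\fint_I\Gamma_{I,J}(x,x')\phi_k(x')\,dx'}{\fint_I\Gamma_{I,J}(x,x')\,dx'} .
\]
The denominator equals $\fint_JW(x,y')\,dy'$, which is at least $\delta$. For $y\in J'$, the same formula with $J'$ in place of $J$ represents $P_k^+Q_k\phi_k$. Therefore
\[
|D_kQ_k\phi_k(x,y)|\le2\delta^{-1}\fint_I|\Gamma_{I,J'}-\Gamma_{I,J}|(x,x')\,dx'\qquad\text{on }I\times J' .
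\]
By the Cauchy--Schwarz inequality and \eqref{eq:gain},
\[
\|D_kQ_k\phi_k\|_{(k)}^2\le8\delta^{-2}\big(\cE_k(W_k)-\cE_{k-1}(W_k)\big).
\]
Finally, since $\cE_N(W_{N+1})=\cE_0(\delta)$,
\[
\sum_k\big(\cE_k(W_k)-\cE_{k-1}(W_k)\big)=\sum_k\big(\cE_k(W_k)-\cE_k(W_{k+1})\big)+\cE_0(\delta)-\cE_0(W_1).
\]
This is $O(\delta^{-4}|E|)$ by \eqref{eq:lip} and \eqref{eq:W}.
\end{proof}

\subsection{Conclusion of the proof of Lemma \ref{lem:key}}
In the Hilbert space $\bigoplus_{k=1}^NL^2(W_k)$ consider
\[
h_i=\big(D_k(Q_kP_k)^if_{k-1}\big)_k,\qquad\Phi(\zeta)=\sum_{i\ge0}\zeta^ih_i=\big(D_ku_k(\zeta)\big)_k .
\]
The left side of \eqref{eq:target} is $\|h_0\|^2$. Lemma \ref{lem:res}, and Lemma \ref{lem:cycle} with $\phi_k=P_k(Q_kP_k)^{i-1}f_{k-1}$, give
\[
\|\Phi(\zeta)\|\lesssim\zeta^{-1/2}\delta^{-1/(2s)}|E|^{1/2}\quad(0<\zeta\le\tfrac12),\qquad\sup_{i\ge1}\|h_i\|\lesssim\delta^{-3}|E|^{1/2}.
\]
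Fix an integer $d\ge1$ and put $\theta=\delta^{3/d}/(2d)$. A finite difference of order $d$ annihilates polynomials of degree less than $d$. Hence
\[
h_0+\sum_{l=1}^d(-1)^l\binom dl\Phi(l\theta)=\sum_{i\ge d}h_i\sum_{l=1}^d(-1)^l\binom dl(l\theta)^i .
\]
We have $d\theta\le\frac12$ and $(d\theta)^d\le\delta^3$. It follows that
\[
\|h_0\|\lesssim_{d,s}\big(\theta^{-1/2}\delta^{-1/(2s)}+(d\theta)^d\delta^{-3}\big)|E|^{1/2}\lesssim_d\delta^{-3/(2d)-1/(2s)}|E|^{1/2}.
\]
Taking $d$ and $s$ large gives \eqref{eq:target}. This completes the proofs of Lemma \ref{lem:key} and Theorem \ref{thm:twisted}. \qed

\section{Endpoints}\label{sec:end}

Here we prove Theorem \ref{thm:sharp}. Sufficiency follows from Theorems \ref{thm:main} and \ref{thm:max}, together with \eqref{eq:Mtriv} and the weak type $(1,1)$ bound for $\cM$. Parabolic scaling forces \eqref{eq:holder}. It remains to exclude the endpoints.

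\subsection{Point masses}
For large $n$ choose rationally independent numbers $u_1,\dots,u_n$ with $|u_i-i|<\frac1{10}$. Let $F_\rho\ge0$ be a sum of smooth bumps of width $\rho$ and integral $1$ centered at the $u_i$. Thus $\|F_\rho\|_1=n$.

For all but countably many $x$, each of the two families
\[
\{(u_i-x)^2:1\le i\le n\},\qquad\{(u_i-x)^{1/2}:u_i>x\}
\]
is rationally independent. Indeed, a nontrivial rational combination of the first family is a polynomial in $x$ with nonzero linear coefficient. A nontrivial combination of the second is analytic to the left of the least $u_i$ that occurs, and its derivative is unbounded near that point. By Kronecker's theorem, the multiples of either family by a real number $N\ge1$ can be made to approximate any prescribed values modulo $1$.

\subsection{The singular integral}
For test functions $F$ on $\R$ define
\begin{align*}
\cC_1F(x)&=\sup_{N\in\R}\Big|\mathrm{p.v.}\int F(x+t)e^{2\pi iNt^2}\frac{dt}t\Big|,\\
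\cC_2F(x)&=\sup_{N\in\R}\Big|\mathrm{p.v.}\int F(x+t^2)e^{2\pi iNt}\frac{dt}t\Big|=\sup_{N\in\R}\Big|\int_0^\infty F(x+s)\sin(2\pi N\sqrt s)\frac{ds}s\Big| .
\end{align*}
Suppose that $T$ is bounded $L^p\times L^q\to L^{r,\infty}$. We claim that $\cC_1$ is of weak type $(p,p)$ and $\cC_2$ is of weak type $(q,q)$. The argument is a variant of \cite[\S5.3]{CDR}.

The open set $\{\cC_1F>\lambda\}$ can be approximated in measure from within by a finite disjoint union $S$ of compact intervals $I_i$, on each of which a single frequency $N_i$ gives a value greater than $\lambda$. Choose smooth $\theta_i$ with disjoint supports and $\one_{I_i}\le\theta_i\le\one_{2I_i}$. Put
\[
f(x,y)=F(x)\varphi(y/\Lambda),\qquad g(x,y)=\sum_i\theta_i(x)e^{2\pi iN_iy}\varphi(y/\Lambda).
\]
For large $\Lambda$ we have $|T(f,g)|>\lambda$ on $S\times[-\Lambda/2,\Lambda/2]$. Hence
\[
\lambda(|S|\Lambda)^{1/r}\lesssim\|F\|_p\Lambda^{1/p}(|S|\Lambda)^{1/q},
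\]
that is, $\lambda|S|^{1/p}\lesssim\|F\|_p$. Interchanging the roles of the variables gives the claim for $\cC_2$.

Neither operator is bounded on $L^\infty$, because $1/t$ and $\sin(2\pi\sqrt s)/s$ are not integrable at infinity. Aligning the phases by Kronecker's theorem gives, for $\ell=1,2$ and almost every $x\in[0,n/2]$,
\[
\liminf_{\rho\to0}\cC_\ell F_\rho(x)\ge\sum_{u_i>x}\frac1{u_i-x}\gtrsim\log n .
\]
By Fatou's lemma, a weak type $(1,1)$ bound would imply $n\log n\lesssim n$. This proves part (1).

\subsection{The maximal function}
Suppose that $M$ has weak type with $p=1$ and $q<\infty$. By Fatou's lemma the bound extends to all of $L^1\times L^q$. Let $J$ be large, $n=2^{J+2}$ and $\Lambda=2n^2$. Write $\|\cdot\|_{\R/\Z}$ for the distance to $\Z$.

For almost every $x\in[0,n/2]$, let $N(x)$ be the first number in a fixed enumeration of the rationals in $[1,\infty)$ such that
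\[
\|N(x)(u_i-x)^2-j/J\|_{\R/\Z}<1/J\quad\text{whenever }2^j\le u_i-x<2^{j+1},\ 1\le j\le J .
\]
Let $f(x,y)=F_\rho(x)\one_{[-\Lambda,\Lambda]}(y)$. Let $g$ be the indicator function of
\[
\{(x,y)\in[0,n/2]\times[-\Lambda,\Lambda]:\|N(x)y\|_{\R/\Z}<3/J\}.
\]
Then $\|f\|_1=2n\Lambda$ and $\|g\|_q^q\lesssim n\Lambda/J$.

Given such an $x$ and $|y|\le\Lambda/2$, choose $1\le j\le J$ with $\|N(x)y+j/J\|_{\R/\Z}\le1/J$. At least $2^{j-1}$ indices $i$ satisfy $2^j\le u_i-x<2^{j+1}$. For each of them, $g(x,y+t^2)=1$ when $t$ is near $u_i-x$. Averaging over $|t|\le2^{j+2}$ shows that $\liminf_{\rho\to0}M(f,g)(x,y)\gtrsim1$. The weak type bound now gives
\[
(n\Lambda)^{1/r}\lesssim n\Lambda\,(n\Lambda/J)^{1/q},
\]
which is false for large $J$.

If $q=1$ and $p<\infty$, interchange the roles of the variables and of the functions, use $(u_i-y)^{1/2}$ in place of $(u_i-x)^2$, and average over $|t|\le2^{(j+2)/2}$. Each of the relevant bumps contributes $\gtrsim2^{-j}$ to this average, and the same contradiction results. This proves part (2). \qed

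\section{Remaining questions}\label{sec:open}

1. We do not know whether the factor $2^{\eps K}$ in Theorem \ref{thm:single} can be replaced by a power of $K$, or removed. The best exponent $\sigma$ in Theorem \ref{q:smooth} is also not addressed here.

2. Estimate \eqref{eq:tail} gives tails that decay faster than any power. What is the true rate of decay? One may also ask for variation norm versions of Theorems \ref{thm:main} and \ref{thm:twisted}.

3. The three-dimensional curved simplex Hilbert transform is bounded in a restricted range \cite{DFR}, and in higher dimensions the obstacle is again a twisted paraproduct. The proof of Lemma \ref{lem:key} uses that there are only two filtrations, and we have not extended it to more.

\end{document}
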